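# Shock formation at a rigid wall for 3D compressible Euler flow with vorticity and entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a plane simple wave of any amplitude travel along a channel with flat rigid walls and break non-degenerately. We prove that every small smooth perturbation, without symmetry and with vorticity and variable entropy, also forms a shock. We follow the solution up to a $C^1$ surface of gradient blowup that runs from wall to wall.

Without boundaries, such solutions remain smooth in geometric coordinates. We show that this is false at a wall. At distance $y$ from the wall, the blowup time is $T(0)+C\kappa y^{7/5}+o(y^{7/5})$. Here $C>0$ is explicit, and $\kappa$ is a linear combination of the vorticity and the entropy gradient at the wall. Consequently, the first singularity never lies at a wall point with $\kappa<0$. For an open set of data it lies exactly on the wall, and there the graph of the solution has unbounded curvature.

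**Keywords:** compressible Euler equations; shock formation; initial-boundary value problem; glancing rays; stable singularity formation.

## 1. Introduction

A compressive plane sound wave steepens until its gradient is infinite, while its amplitude stays bounded. Starting with Alinhac [A2] and Christodoulou [C], this process has been shown to persist without symmetry. The resulting picture is that the solution stays smooth in suitable geometric coordinates, and the singularity is a degeneration of those coordinates. Luk and Speck [LS] established this picture for nearly plane waves on $\mathbb R\times\mathbb T^2$ with vorticity and entropy.

Physical plane waves are guided by walls. We show that a shock still forms in that setting, but that arbitrarily small vorticity or entropy gradient changes the singularity.

Let $\Pi=[0,1]\times\mathbb T$ and $\Sigma=\mathbb R\times\Pi$, with coordinates $(x,y,z)$. The unknown $U=(p,v,s)$ consists of the pressure, velocity and entropy. With $B=\partial_t+v\cdot\nabla$, the equations are
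$$Bp+\rho c^2\operatorname{div}v=0,\qquad \rho Bv+\nabla p=0,\qquad Bs=0,\qquad v_2|_{y=0,1}=0.\tag{1.1}$$
The density $\rho(p,s)>0$ is any smooth function with $c^{-2}=\partial_p\rho>0$.

We fix a background solution $\bar U$ with the following properties.

1. It is a plane simple wave. Thus $\bar s$ is constant, $\bar v_2=\bar v_3=0$, and $\bar v_1$ is a function of $p$ with derivative $1/(\rho c)$. With $\lambda(p)=\bar v_1+c$, the pressure equals $p_0(\xi)$ on the line $x=\xi+t\lambda(p_0(\xi))$. The profile $p_0$ is smooth and constant near $\pm\infty$.
2. The function $(\lambda\circ p_0)'$ has a unique global minimum point $\xi_*$, and the minimum is negative and non-degenerate.

The background breaks at time $\bar T=-1/(\lambda\circ p_0)'(\xi_*)$.

**Theorem 1.1 (Main theorem, rough version).** *Every solution of (1.1) with smooth compatible data sufficiently close to $\bar U(0)$ has the following properties.*

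1. *It is smooth for $t<T(y,z)$, where $T$ is $C^1$-close to $\bar T$. On $t=T(y,z)$ its gradient blows up exactly on a two-dimensional surface, the crease, which meets both walls.*
2. *It stays bounded in $C^{1/3}$, and its vorticity and entropy gradient stay small.*
3. *Let $\kappa(z)$ be the inward normal derivative of the propagation speed where the crease meets $y=0$. Then, with an explicit $\mathcal C(z)>0$,*
$$T(y,z)=T(0,z)+\tfrac57\,\mathcal C(z)\,\kappa(z)\,y^{7/5}+o(y^{7/5}).$$
4. *Where $\kappa\neq0$, the graph of the solution has unbounded curvature.*

*For a nonempty open set of such data, all the first singular points lie on a wall and have $\kappa>0$.*

Precise statements are in Section 4.

**Remark 1.2 (Failure of geometric smoothness).** In [C, LS] the fluid variables are smooth in geometric coordinates, and their transversal derivative does not vanish at singular points. The graph $\{(t,x,y,z,U)\}$ is therefore smooth up to the singularity. By part 4, this conclusion fails for an open set of data in a channel, whichever geometric coordinates one tries. Reflection across the wall does not reduce the problem to [LS], because the even extensions of $v_1$ and $s$ are in general only Lipschitz.

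**Remark 1.3 (The sign of $\kappa$).** The ray that carries the singularity is tangent to the wall. If $\kappa>0$, sound is refracted towards the wall, and the ray is gliding in the terminology of [MS]. If $\kappa<0$, it is diffractive. Thus gliding walls trap the first singularity and diffractive walls expel it.

**Remark 1.4 (Scope).** Unlike [LS], we do not need small amplitude, and we go past the first singular time. On the other hand, we assume non-degeneracy in the $x$ direction, as in [AS1]. No non-degeneracy in $(y,z)$ is required. We do not treat curved walls or the development of the shock.

### 1.1. Ideas of the proof

*Coordinates.* We use a multiple $u$ of the pressure deviation as a coordinate, and write $x=X(t,u,y,z)$ and $\mu=X_u$. No eikonal equation is solved. Near a singular wall point, $P=X_y$ and a multiple $Q$ of $\partial_y^2v_2$ approximately solve
$$P_t=\kappa+\mu Q,\qquad Q_u=-c_0P_{yy},\qquad P|_{y=0}=0,$$
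where $\mu\approx\tau+u^2$ and $\tau=T-t$. This is a linearized Zabolotskaya–Khokhlov system [ZK]. On the wall it forces $Q=-\kappa/\mu$, which is the obstruction to smoothness. Its scales are $u\sim\tau^{1/2}$ and $y\sim\tau^{5/4}$, and the singular part of $X$ has size $\kappa\tau^{9/4}$.

*Energy estimates.* We estimate high derivatives at exactly this size. A weight that increases in $u$ yields a spacetime integral controlling the waves that cross the front. The commutator terms of critical size are triangular, so they can be handled by induction on the multi-index.

*The wall.* The triangular structure forces us to commute with normal derivatives, which violate the boundary condition. Each boundary term contains a jet that would vanish under reflection symmetry. We trace all such jets back to the normal derivatives of $v_1$, $v_3$ and $s$. Vorticity causes an apparent loss of one derivative here. We remove it by integrating by parts along particle paths in the wall.

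*The exponent.* Since the estimates are sharp, we can rescale at a wall point and pass to a limit. A Liouville argument identifies the limit with an explicit integral.

### 1.2. Related works

Shock formation without symmetry was proved for irrotational flow in [A2, C], and for nearly plane waves in [SHLW]. Vorticity and entropy were included in [LS2, LS, BSV]. The crease and nearby parts of the maximal development were constructed by Abbrescia–Speck [AS1, AS2] and Shkoller–Vicol [SV]. Klainerman–Wang–Yang–Yu [KWYY] treat general small compactly supported irrotational data in 3D. None of these works has a physical boundary. The descriptions of shock formation with a boundary that we know of are in effect one-dimensional, as in [CYZ].

Several tools are borrowed.

- The good unknown is Alinhac's [A1].
- Monotone weights in a characteristic variable appear in [A3, LS].
- Recovering low derivatives by integrating singular high derivatives in time is Christodoulou's descent scheme [C].
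- The damping of high derivatives by self-similar weights is used in [BSV].
- Hodograph variables are classical. A formal multi-dimensional expansion at a shock is given in [EGHP].
- The rescaling and Liouville argument follows the pattern of [Si].

### 1.3. Structure of the paper

Sections 2–6 contain the setup, the main theorems, the equations and the bootstrap assumptions. Sections 7–10 prove the a priori estimates. Section 11 constructs the crease, Section 12 computes its shape at the wall, and Section 13 locates the first singularity.

## 2. Geometric setup

### 2.1. Notation and constants

Write $W=(v,s)$, $V=v_2$ and $W'=(v_1,v_3,s)$. Fix $K\ge1$ with $K\ge2\sup(|\bar v|+\bar c)$.

The parameters are chosen in the order $u_0,m_0,m,\tau_0,N,\varepsilon_0$. The integer $m$ is odd, with $m\ge400m_0$. Constants $C_\diamond$ depend only on the equation of state, the background and $u_0$. Implicit constants may also depend on $m$, but in Sections 7–10 they do not depend on $\tau_0$. We set $\delta=\tau_0^{1/24}$ and assume $\varepsilon^{1/2}\le\delta$.

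### 2.2. Hodograph coordinates

Let $p_*=p_0(\xi_*)$ and $\varsigma=-1/\lambda'(p_*)$, and define $u$ by $p=p_*+\varsigma u$. Near $\xi_*$ we can solve $p_0(\xi)=p$ for $\xi=\xi(u)$. The background becomes
$$x=\bar X(t,u)=\xi(u)+t\lambda(p_*+\varsigma u),\qquad W=\bar W(u).$$
The function $\bar\mu=\bar X_u$ satisfies
$$\bar\mu=\bar T-t+O(u^2+|u||\bar T-t|),\tag{2.1}$$
and $\bar\mu(\bar T,\cdot)$ has a non-degenerate minimum at $0$. Fix $u_0$ so that $-\frac32\le\bar\mu_t\le-\frac34$ and $\bar\mu_{uu}(\bar T,u)>0$ for $|u|\le2u_0$.

We describe the perturbed solution in the same way, by functions $X$ and $W$ of $(t,u,y,z)$. Derivatives refer to these coordinates, except for $\partial_x$, $\nabla$ and $B$. The symbol $\partial$ without an index stands for $(\partial_t,\partial_y,\partial_z)$. Set
$$Y=X-\bar X,\qquad w=W-\bar W,\qquad \mu=X_u,\qquad \nu=(1,-X_y,-X_z),\qquad q=(u,W,\partial X),$$
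$$D=\partial_t+V\partial_y+v_3\partial_z,\qquad a=DX-v_1,\qquad \mathcal B=a\partial_u-\mu D.$$
Note that $\partial W=\partial w$, and that $a=c$ for the background. The chain rule gives
$$\mu\nabla f=\nu f_u+\mu(0,f_y,f_z),\qquad \mu B=-\mathcal B.\tag{2.2}$$

### 2.3. Subsets of spacetime

Let $t_0=\bar T-2\tau_0$ and $t_1=\bar T-\tau_0$. A *roof* is a function $\psi:\Pi\to[t_1,\bar T+\tau_0]$ with Lipschitz constant at most $1/(8K)$. Given a roof, put
$$\mathcal M_\psi=\{t_0\le t<\psi(y,z),\ |u|\le u_0\},\qquad \tau=\psi-t,\qquad d=\min(y,1-y).$$

The *column* centered at $(t,y,z)$ consists of the points $(t',u,y',z')\in\mathcal M_\psi$ with $|t'-t|,|y'-y|,|z'-z|\le\tau(t,y,z)/4$. A *cell* is a box in a column whose sides in $(t,u,y,z)$ are comparable to $\tau,\tau^{1/2},\tau^{5/4},\tau$.

## 3. Weights and energies

In all our uses, $\mu(t,\cdot,y,z)$ is positive and strictly convex, with an interior minimum $\mu_*$ at $u=u_*(t,y,z)$. Define
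$$r=\mu/\tau,\qquad g=r^{-1/4}+\tau^{1/4}r^{1/2},\qquad \beta=1+\tau^{1/2}r,\qquad b=\tau(\tau+d)^{1/4},$$
$$\omega=\big(\zeta+\sqrt{1+\zeta^2}\big)^{1/12},\qquad \zeta=(u-u_*)/\sqrt{\mu_*}.$$
For a multi-index $\gamma=(\gamma_t,\gamma_u,\gamma_y,\gamma_z)$, let
$$Z^\gamma=\tau^{\gamma_t+\gamma_u/2+\gamma_z}\,b^{\gamma_y}\,\partial^\gamma,\qquad [\gamma]=\gamma_t+\tfrac12\gamma_u+\gamma_y+\gamma_z,\qquad \langle\gamma\rangle=[\gamma]+\tfrac14\gamma_y.$$
The prefactor in $Z^\gamma$ is never differentiated. The unit multi-indices are $e_t,e_u,e_y,e_z$. Note that $\tau^{5/4}\le b\le\tau$.

Our norm and energies are
$$\|f\|^2=\sup_{\text{columns}}\int\omega|f|^2\,\tau^{-15/4}\,dt\,du\,dy\,dz,$$
$$A_\gamma=\Big\|\frac{Z^\gamma Y}{\tau^{9/4}r^{1/2}}\Big\|+\Big\|\frac{g\,Z^\gamma w}{\tau^{3/2}}\Big\|,\qquad A=\varepsilon+\max_{|\alpha|=m}A_\alpha .$$
The factor $\tau^{15/4}$ is the volume of a cell. We say that $f$ *has size* $\mathfrak s$ if $\|f/\mathfrak s\|\lesssim A$.

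## 4. Assumptions on the data and statement of the main theorems

The data $U_0$ are smooth and compatible, meaning that all time derivatives of $v_2$ computed from (1.1) vanish on the walls at $t=0$. We assume
$$\|U_0-\bar U(0)\|_{H^N(\Sigma)}\le\varepsilon\le\varepsilon_0.\tag{4.1}$$
Open sets of data refer to the $H^N$ topology on smooth compatible data. Constants in this section depend only on the background and the equation of state.

**Theorem 4.1 (Shock formation up to the walls).** *There are $N$ and $\varepsilon_0$ with the following property. Under (4.1), there is a function $T$ with $\|T-\bar T\|_{C^1(\Pi)}\le C\varepsilon$, and (1.1) has a unique smooth solution on $\{0\le t<T(y,z)\}$. Moreover:*

1. *The hodograph coordinates are valid on $\mathcal M_T$. The functions $X,\partial X,\mu,\mu_t,\mu_z,\mu_u,\mu_{uu},W,\partial W,W_u$ extend continuously to $t=T$ and are within $C\varepsilon$ of their background values.*
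2. *The function $\mu$ vanishes exactly on the crease $\{t=T,\ u=u_*\}$. Everywhere else the solution is smooth up to $t=T$.*
3. *Let $x_*=X(t,u_*,y,z)$. On $\mathcal M_T$,*
$$|\nabla U|\approx|\partial_xp|\approx\big(T-t+|x-x_*|^{2/3}\big)^{-1}.$$
*Outside $\mathcal M_T$ the gradient is bounded.*
4. *$U$ is bounded in $C^{1/3}$, and $|\operatorname{curl}v|+|\nabla s|\le C\varepsilon$.*

At the crease point above $(0,z)$, define
$$\kappa=\nu\cdot\partial_yv+|\nu|\,\partial_yc,\qquad L=\partial_t+\Big(v_3-\frac{cX_z}{|\nu|}\Big)\partial_z,$$
$$\mathcal C=\frac{5}{2\cos(\pi/5)}\Big(\frac{\mu_{uu}}{15}\Big)^{3/5}\Big(\frac{2|\nu|}{c}\Big)^{1/5}\frac1{|L\mu|^{4/5}\,|\mu_t|}.\tag{4.2}$$
On the wall $X_y=0$, so $\partial_y$ agrees there with the Cartesian normal derivative. The same definitions and results apply at $y=1$, with the inward normal.

**Theorem 4.2 (The crease at the wall).** *There is a function $\varpi(y)$, independent of the data and tending to $0$ as $y\to0$, such that*
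$$\big|\partial_yT(y,z)-\mathcal C(z)\kappa(z)\,y^{2/5}\big|\le\varepsilon\,\varpi(y)\,y^{2/5}.$$

A *first singular point* is a crease point at which $T$ is minimal.

**Corollary 4.3 (Nature and location of the first singularity).**

1. *Near a wall point of the crease with $\kappa\ne0$, the function $T$ is not $C^{1,\theta}$ for any $\theta>2/5$, and the graph of $U$ has unbounded curvature.*
2. *A first singular point on a wall has $\kappa\ge0$.*
3. *Every neighborhood of $\bar U(0)$ contains a nonempty open set of data whose first singular points all lie on $y=0$ and have $\kappa>0$. It also contains a nonempty open set of data with no first singular point on a wall.*

## 5. Reformulation of the equations

**Lemma 5.1.** *Where $\mu,a>0$, the Euler equations are equivalent to*
$$F_0:=H+\mu\ell=0,\qquad F_1:=\mathcal BW-G=0,\tag{5.1}$$
*with*
$$H=\frac\varsigma\rho\Big(|\nu|^2-\frac{a^2}{c^2}\Big),\qquad \ell=a(V_y+\partial_zv_3)+\nu\cdot Dv,\qquad G=\Big(\frac{\varsigma\nu}\rho,0\Big).$$
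*On the walls, $V=X_y=0$ and $\mathcal B$ is tangential.*

*Proof.* Let $F_{1,v}$ be the velocity part of $F_1$. By (2.2),
$$\mu\,(\rho Bv+\nabla p,\ \rho Bs)=-\rho F_1,\qquad a\mu\Big(\frac{Bp}{\rho c^2}+\operatorname{div}v\Big)=F_0+\nu\cdot F_{1,v}.\tag{5.2}$$
The $V$ component of $F_1=0$ reads $\varsigma X_y=-\rho\mathcal BV$. This gives the last claim. ∎

Observe that $H$, $G$ and $a$ are smooth functions of $q$. The quantities $\ell$ and $DW$ are linear in $\partial w$, with coefficients smooth in $q$.

Let $\dot F=\dot F[\dot X,\dot W]$ be the linearization of (5.1) at a solution. The corresponding variations at fixed Cartesian position are
$$p^\circ=-\frac{\varsigma\dot X}\mu,\qquad W^\circ=\dot W-\frac{\dot XW_u}\mu=W^\flat+\Big(\frac{p^\circ\nu}{\rho a},0\Big),\qquad\text{where } W^\flat=\dot W-\frac{\dot X\,DW}a.$$
Put $e=(p^\circ)^2/(2\rho c^2)+\rho|W^\circ|^2/2$.

**Lemma 5.2 (Energy identity).** *Suppose $(X,W)$ is $C^1$-close to the background. Then $\mu e\approx\dot X^2/\mu+\mu|W^\flat|^2$. For any weight $\varphi\ge0$, with integrals over $(u,y,z)$ and up to fluxes through $u=\pm u_0$,*
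$$\begin{aligned}\frac d{dt}\int\varphi\mu e+\frac12\int\varphi_u\,a\rho|W^\flat|^2
={}&\int\mu\big(eD\varphi+p^\circ v_2^\circ\varphi_y+p^\circ v_3^\circ\varphi_z\big)+\int O(\varphi+\mu|\varphi_u|)\,e\\
&+\int\varphi\Big(\frac{p^\circ\dot F_0}a-\rho W^\flat\cdot\dot F_1\Big)+\varsigma\Big[\int\varphi\dot X\dot V\,du\,dz\Big]_{y=0}^{y=1}.\end{aligned}\tag{5.3}$$
*The implicit constants are of type $C_\diamond$.*

*Proof.* The Cartesian first derivatives of $U$ are $O(1/\mu)$. Linearizing (5.2) and pairing with $(p^\circ,W^\circ)$ gives, in Cartesian coordinates,
$$\partial_te+\operatorname{div}(ev+p^\circ v^\circ)=\mu^{-1}\big(p^\circ\dot F_0/a-\rho W^\flat\cdot\dot F_1+O(e)\big).$$
Multiply by $\varphi$ and integrate, using (2.2) and $dx=\mu\,du$. The terms containing $\varphi_u$ are $-\varphi_u(ae-p^\circ\nu\cdot v^\circ)$. Completing the square and using $H=-\mu\ell$,
$$ae-p^\circ\nu\cdot v^\circ=\tfrac12a\rho|W^\flat|^2+\frac{(p^\circ)^2\mu\ell}{2\varsigma a}.$$
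Finally, $\mu p^\circ v_2^\circ=-\varsigma\dot X\dot V$ on the walls. ∎

## 6. Localization, bootstrap assumptions and the main a priori estimate

### 6.1. Local theory

We use the standard local theory for (1.1) from [Sch, BdV], transferred to the channel by finite speed of propagation.

**(L1)** Smooth compatible data launch a smooth solution, for a time controlled by their range and their local $H^3$ norms. Suppose a smooth solution exists on a closed time interval, and let $k\ge4$. Then data that are close in $H^k$ launch solutions on the same interval. These depend on the data in a Lipschitz manner in $H^{k-1}$ and differentiably in $H^{k-2}$.

**(L2)** Smooth solutions are unique in domains of determinacy.

We also use an elementary way of restoring compatibility.

**(L3)** The $j$th compatibility condition prescribes $\partial_y^jp$ for odd $j$, and $\partial_y^jv_2$ for even $j$. The prescribed value is a smooth function of derivatives of total order at most $j$ and normal order less than $j$. Hence compatibility can be restored recursively, by changing $p$ and $v_2$ near the set where it fails. Use a right inverse of the trace map for $j<k$, and Borel's construction with thin cutoffs for $j\ge k$. For data that are $H^k$-close to plane data, with $k\ge4$, the $H^k$ norm of the change is bounded by a multiple of that distance.

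**Lemma 6.1 (Localization).** *Let $\tau_0$ be small and $N$ large. The solution exists for $t\le t_1$. For $t_0\le t\le\bar T+\tau_0$ it also exists outside the interval*
$$\bar X(t_0,-u_0/4)-K(t-t_0)<x<\bar X(t_0,u_0/4)+K(t-t_0).$$
*In both regions it is $O(\varepsilon)$-close to the background in $C^{m+1}$. After multiplying $\varepsilon$ by a constant depending on $\tau_0$, we have*
$$\|(Y,w)\|_{C^{m+1}}\le\varepsilon\quad\text{on }\{t_0\le t\le t_1\}\cup\{u_0/2\le|u|\le u_0\}.\tag{6.1}$$

*Proof.* The first region is covered by (L1). At time $t_0$, the background has bounds independent of $\tau_0$ outside the interval $|u|\le u_0/8$. Replace it on that interval by a profile with such bounds. Add $U-\bar U$, and apply (L3) inside $|u|<u_0/4$. By (L1), the resulting solution lives for a time independent of $\tau_0$. By (L2), it supplies the solution in the second region. For small $\tau_0$, that region contains the level sets $u_0/2\le|u|\le u_0$. ∎

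### 6.2. Bootstrap assumptions

Call a roof $\psi$ *regular* if the solution is smooth on $\{t\le\psi\}$ and $\partial_xu>0$ between the level sets $u=\pm u_0$. For a regular roof, the bootstrap assumptions on $\mathcal M_\psi$ are
$$|(Y,\partial Y,Y_u,Y_{ut},Y_{uu},Y_{uuu},w,\partial w,w_u)|+\frac{\tau|\partial Y_u|}{\mu}+\frac{\tau|\partial Y_{uu}|}{\mu^{1/2}}\le\varepsilon^{1/2},\qquad A\le\varepsilon^{1/2}.\tag{6.2}$$

**Theorem 6.2 (Main a priori estimate).** *For a suitable choice of parameters, (6.2) implies the same bounds with $C\varepsilon$ in place of $\varepsilon^{1/2}$.*

We assume (6.2) throughout Sections 7–10.

## 7. Lower-order and pointwise estimates

By (6.2), we have $-2\le\mu_t\le-\frac12$ and $\mu_{uu}\approx1$. Since $\mu>0$ on the roof, $\frac12\le r\le C_\diamond/\tau$. Also $\partial\mu_*=\partial\mu$ and $\partial u_*=-\partial\mu_u/\mu_{uu}$, evaluated at $u_*$. Hence, with constants of type $C_\diamond$,
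$$\mu\approx\mu_*+(u-u_*)^2,\quad |\mu_u|\lesssim\mu^{1/2},\quad \frac{\omega_u}\omega\approx\mu^{-1/2},\quad \omega^{\pm1}\lesssim r^{1/24},\quad \frac{|\partial\mu|}\mu+\frac{|\partial\omega|}\omega\lesssim\frac1\tau.\tag{7.1}$$
In particular, all weights vary by bounded factors on a cell. We constantly use
$$g\gtrsim\max\big(r^{-1/4},\ \tau^{1/4}r^{1/2},\ \tau^{1/12}\big),\qquad g^2\lesssim\beta\lesssim r,\qquad \tau^{3/4}r^{1/2}g\lesssim1.\tag{7.2}$$

**Lemma 7.1 (Descent in $L^2$).** *If $m_0$ is large in terms of $C_\diamond$, then for $m_0\le|\gamma|\le m$,*
$$A_\gamma\lesssim\varepsilon+A_{\gamma+(m-|\gamma|)e_t}.$$

*Proof.* Write $\partial^\gamma(Y,w)$ as its value at $t_0$ plus the time integral of $\partial^{\gamma+e_t}(Y,w)$. Split the integral into pieces on which the distance to the roof is about $2^j\tau$. Over a given column, each piece lies in boundedly many columns. The ratio of the prefactors of $Z^\gamma$ is $\lesssim2^{-j[\gamma]}$. By (7.1), all other factors in the norms change by at most $2^{C_\diamond j}$. Since $[\gamma]\ge m_0/2$, Minkowski's inequality and (6.1) give $A_\gamma\lesssim\varepsilon+A_{\gamma+e_t}$. Now iterate. ∎

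**Lemma 7.2 (Pointwise estimates).** *For $m_0\le|\gamma|\le m-3$,*
$$|Z^\gamma Y|\lesssim A\tau^{9/4}r^{1/2}\omega^{-1/2},\qquad |Z^\gamma w|\lesssim A\tau^{3/2}g^{-1}\omega^{-1/2}.\tag{7.3}$$
*For $|\gamma|\le m-3$,*
$$|\partial^\gamma Y|\lesssim A\big(1+\mu^{1/2}\tau^{13/8-\langle\gamma\rangle}\big),\qquad|\partial^\gamma w|\lesssim A\big(1+\tau^{11/8-\langle\gamma\rangle}\big).\tag{7.4}$$
*For $1\le|\gamma|\le m-4$,*
$$|Z^\gamma(Y_t,Y_z,w,w_u)|\lesssim A\tau^{1/2},\qquad|Z^\gamma Y_y|+\mu^{1/2}|Z^\gamma\partial w|\lesssim A\tau^{3/8},\qquad|Z^\gamma\partial w|\lesssim A\tau^{1/8},\tag{7.5}$$
$$|Z^\gamma\mu|\lesssim\begin{cases}\tau r^{1/2},&\gamma=e_u,\\ \tau,&\gamma=e_t\text{ or }2e_u,\\ A\tau,&\gamma=e_y\text{ or }e_z,\\ \tau^{9/8},&\text{otherwise.}\end{cases}\tag{7.6}$$
*Finally,*
$$|V|\lesssim b/\tau,\qquad|X_y|\lesssim r^{1/2}\,b/\tau.\tag{7.7}$$

*Proof.* Sobolev embedding on cells and Lemma 7.1 give (7.3). Since $\omega^{-1/2}\lesssim\tau^{-1/48}$, the right sides of (7.3) are bounded by
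$$A\mu^{1/2}\tau^{13/8}\qquad\text{and}\qquad A\min\big(\tau^{11/8},\,\mu^{-1/2}\tau^{13/8}\big).$$
Now integrate in time from $t_0$, at fixed $(u,y,z)$. At the earlier point where the distance to the roof is $\tau'$, the value of $\mu$ lies between $\mu$ and $\mu+2\tau'$. This gives (7.4). No logarithms occur, because $\langle\gamma\rangle\in\frac14\mathbb Z$.

Similarly, for $f$ a component of $(Y,w)$ or a first derivative of one,
$$|Z^\gamma f|\lesssim\varepsilon\tau^{[\gamma]}+\int_\tau^{\psi-t_0}(\tau/\tau')^{[\gamma]}\,|Z^{\gamma+e_t}f|\,\frac{d\tau'}{\tau'}.\tag{7.8}$$
So a bound $A\tau^\theta$ at order $m_0$, with $\theta\notin\frac12\mathbb Z$, gives $A\tau^{\min(\theta,[\gamma])}$ at lower orders. We apply this with $\theta=\frac58$ for $Y_t,Y_z,w,w_u$, with $\theta=\frac38$ for $Y_y$, with $\theta=\frac18$ for $\partial w$, and with $\theta=\frac98$ for $Y_u$. The bound $A\mu^{-1/2}\tau^{3/8}$ for $\partial w$ also descends, since $\mu$ is larger at earlier times. Together with (7.1), this proves (7.5) and (7.6).

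For (7.7), move back in time by $\min(d,t-t_0)$ and then horizontally to the wall, where $V=X_y=0$. Along this path, (7.4) and (6.1) give $|V|\lesssim d$ and
$$|X_y|\lesssim(\tau+d)^{3/8}+(\mu+d)^{1/2}(\tau+d)^{1/8}\lesssim(\tau+d)^{1/4}r^{1/2}.\qquad∎$$

## 8. Estimates for the commutator terms

Let $S^\gamma$ be $\dot F[\partial^\gamma Y,\partial^\gamma w]$ multiplied by the prefactor of $Z^\gamma$. For multi-indices of length $m$, write $\alpha'\prec\alpha$ if $\alpha'_u<\alpha_u$, or if $\alpha'_u=\alpha_u$ and $\alpha'_y>\alpha_y$. Put
$$R_\alpha=\varepsilon+\delta A+\max_{\alpha'\prec\alpha}A_{\alpha'}.$$

**Proposition 8.1.**

1. *If $|\alpha|=m$, then $\|S_0^\alpha/(\tau^{5/4}r^{1/2})\|+\|S_1^\alpha/(\tau g)\|\lesssim R_\alpha$.*
2. *If $|\gamma|=m-1$, then $S_0^\gamma$ and its first $Z$-derivatives have size $\tau^{5/4}r/g$. Likewise, $S_1^\gamma$ and its first $Z$-derivatives have size $\tau\beta/g$.*

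*Proof.* *Step 0: Bookkeeping.* Apply $Z^\gamma$ to (5.1) for the solution and for the background, and subtract. Split every differentiated factor into its background and perturbation parts. Then $S^\gamma$ is a sum of products. The *order* of a factor is the number of these derivatives that fall on it.

Suppose a product has no perturbation factor of order at least $m_0$. It still contains a perturbation factor or a coefficient that is $O(A)$. By (7.5) and (7.6) it is $O(A\tau^{|\gamma|/(8m_0)})$. For $|\gamma|\ge m/4$ this is $O(A\tau^{12})$, and we discard it.

In any other product, call the perturbation factor of largest order *high*. There is at least one further differentiated factor. These *low* factors obey (7.5) and (7.6), without the $A$ for background factors. In particular, low derivatives of $q$ and $W_u$ are $O(\tau^{3/8})$. By Lemma 7.1, the high factors have the following sizes.

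| $Z^\gamma$ applied to | $Y_y$ | $Y_t,Y_z$ | $Y_u$ | $w_y$ | $w_t,w_z$ | $w_u$ | $w$ |
|---|---|---|---|---|---|---|---|
| size | $\tau r^{1/2}$ | $\tau^{5/4}r^{1/2}$ | $\tau^{7/4}r^{1/2}$ | $\tau^{1/4}/g$ | $\tau^{1/2}/g$ | $\tau/g$ | $\tau^{3/2}/g$ |

Thus a high derivative of $q$ has size $\tau r^{1/2}$. The same bookkeeping applies to $Z^\gamma H$, $Z^\gamma\ell$ and $Z^\gamma DW$, since $H$, $\ell$ and $DW$ vanish on the background.

Note that $\tau^{5/4}r^{1/2}\le\tau g$. So any term of size $\tau^{11/8}r^{1/2}$ contributes $O(\delta A)$ to either norm in part 1.

*Step 1: Terms without $\mu$.* The terms coming from $H$ and $aW_u-G$ with a high derivative of $q$ have size $\tau^{11/8}r^{1/2}$. Those with a high derivative of $w_u$ occur only in $S_1$. They have size $\tau^{11/8}/g\lesssim\tau^{5/24}\cdot\tau g$.

*Step 2: Terms of $\mu\ell$ and $\mu DW$ in which $\mu$ is not differentiated.* If the high factor comes from $q$, then $\mu$ times a low factor is $O(\tau^{3/8})$ by (7.5). If it comes from $\partial w$, the low factor comes from $q$, and the size is $\tau r\cdot\tau^{3/8}\cdot\tau^{1/4}/g$. In both cases the size is at most $\tau^{11/8}r^{1/2}$.

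The remaining terms are $Z^{\gamma'}\mu\,Z^\gamma\ell$ and $Z^{\gamma'}\mu\,Z^\gamma DW$, with $\gamma+\gamma'=\alpha$ and $\gamma'\neq0$. If $|\gamma'|>m/2$, they have size $\tau^{7/4}r^{1/2}$. From now on assume $|\gamma'|\le m/2$.

*Step 3: The terms $Z^{\gamma'}\mu\,Z^\gamma DW$.* By (7.7), $VZ^\gamma w_y$ has size $\tau^{1/2}/g$. By the table and (7.5), so does all of $Z^\gamma DW$. The product therefore has size $\tau^{3/2}r^{1/2}/g\lesssim\tau^{1/6}\cdot\tau g$.

*Step 4: The terms $Z^{\gamma'}\mu\,Z^\gamma\ell$.* Up to terms of size $\tau^{1/2}/g+\tau r^{1/2}$, the quantity $Z^\gamma\ell$ is a bounded multiple of $Z^\gamma w_y$. Hence
$$\big\|Z^\gamma\ell/(\tau^{1/4}r^{1/2})\big\|\lesssim A_{\gamma+e_y}+\delta A,\qquad m/4\le|\gamma|\le m-1.\tag{8.1}$$
The last two cases of (7.6) contribute $O(\delta A)$. If $\gamma'=e_t$, the index $\gamma+e_y$ precedes $\alpha$. If $\gamma'=2e_u$, the index $\gamma+e_y+e_t$ precedes $\alpha$, and we use Lemma 7.1.

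It remains to treat $\gamma'=e_u$. Here we need the stronger bound $\|Z^\gamma\ell/\tau^{1/4}\|\lesssim R_\alpha$. We use the equation $F_0=0$ in the form
$$Z^\gamma\ell=-\mu^{-1}Z^\gamma H-\mu^{-1}\sum_{0<\gamma''\le\gamma}\binom{\gamma}{\gamma''}Z^{\gamma''}\mu\;Z^{\gamma-\gamma''}\ell.$$
Every index that appears below has fewer $u$-derivatives than $\alpha$.

In the sum, $|Z^{\gamma''}\mu|/\mu\lesssim r^{-1/2}$ when $|\gamma''|\le m/2$, so (8.1) suffices. The other terms of the sum have size $\tau^{3/4}$.

Next, $Z^\gamma H=H_{\partial X}\cdot Z^\gamma\partial Y$ up to terms of size $\tau^{11/8}r^{1/2}$. By (7.7),
$$|H_{X_y}|\lesssim|X_y|+|V|\lesssim r^{1/2}b/\tau.$$
Therefore $\|Z^\gamma H/(\mu\tau^{1/4})\|\lesssim A_{\gamma+e_t}+A_{\gamma+e_y}+A_{\gamma+e_z}+\delta A$. This proves part 1.

*Step 5: Proof of part 2.* The quantities in question are sums of products of the same kinds. Products containing a low derivative of $\mu$ have size at most $\tau r^{1/2}\cdot\tau^{1/4}/g$. By the earlier steps, all others have size $\tau^{5/4}r^{1/2}$ in $S_0$ and $\tau g$ in $S_1$. Now apply (7.2). ∎

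## 9. Estimates at the wall

Fix a cell with a face $\Gamma$ on $y=0$. Freeze $\tau,r,g,\beta,\omega$ at its center, and rescale the cell to unit size. In this section $Z_t,Z_u,Z_y,Z_z$ are the rescaled coordinate derivatives. They agree with the earlier operators up to bounded factors.

Write $f_{(j)}=Z_y^jf|_\Gamma$, let $|\cdot|_k$ be the $H^k(\Gamma)$ norm, and put $k_j=m-j-\frac12$.

By Section 7 and $V=X_y=0$ on $\Gamma$, the following are bounded on the cell:
$$q,\ \frac{\mu}{\tau r},\ \partial W,\ W_u,\ \frac{X_y}{\tau^{1/4}}\ \text{ in }H^{m-1};\qquad\frac V{\tau^{5/4}}\ \text{ in }H^m;\qquad\frac{Za}{\tau^{1/2}}\ \text{ in }H^{m-2}.\tag{9.1}$$

Under reflection in $y$, the functions $X$ and $W'$ would be even and $V$ would be odd. Call a jet on $\Gamma$ *asymmetric* if it would then vanish. We measure such jets by
$$\mathfrak d=r^{-1}\|w_y\|_{H^{m-1}}+\|Z_{t,z}w_y\|_{H^{m-2}}.$$
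For odd $i\le m-2$, the trace theorem gives
$$|W'_{(i)}|_{k_i}\lesssim\tau^{5/4}r\mathfrak d,\qquad|Z_{t,z}W'_{(i)}|_{k_i-1}\lesssim\tau^{5/4}\mathfrak d.\tag{9.2}$$

### 9.1. The asymmetric jets

**Lemma 9.1.** *For even $i\le m-1$,*
$$|V_{(i)}|_{k_i}\lesssim\tau^{3/2}\mathfrak d,\qquad|\mathcal BV_{(i)}|_{k_i}+|(X_y)_{(i)}|_{k_i}\lesssim\tau\beta\mathfrak d.\tag{9.3}$$

The second bound has one more derivative than the trace theorem would give.

*Proof.* For $i=0$ all three quantities vanish. Let $j\le m-2$ be odd, and assume (9.3) for even $i<j$. We prove it for $i=j+1$.

By parity, every Leibniz term below contains an asymmetric jet. We bound that jet by (9.2) or by induction, and the other factors by (9.1). For the products we use $H^{k'}\cdot H^{k''}\subset H^k$ on $\Gamma$, valid when $k',k''\ge k\ge0$ and $k'+k''-k>\frac32$. The last condition always holds, since $m$ is large. Note that a function in $H^{m-1}$ carrying at most $l-1$ normal derivatives has trace in $H^{k_l}$.

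*Step 1: Coefficients.* Let $f(q)$ be smooth and even in the pair $(V,X_y)$. We claim that for odd $l\le j$,
$$|f(q)_{(l)}|_{k_l}\lesssim\tau^{5/4}r\mathfrak d,\qquad|\mu_{(l)}|_{k_l}\lesssim\tau^{7/4}\beta\mathfrak d.\tag{9.4}$$
Indeed, $(X_{t,z})_{(l)}=\tau^{1/4}Z_{t,z}(X_y)_{(l-1)}$ and $\mu_{(l)}=\tau^{3/4}Z_u(X_y)_{(l-1)}$. These are controlled by induction, and the odd jets of $W'$ are controlled by (9.2). Any other chain rule term contains an even jet of $V$ or $X_y$, which is $O(\tau\beta\mathfrak d)$. Since $f$ is even, it also contains a second jet of $V$ or $X_y$, which is $O(\tau^{1/4})$.

*Step 2: Transport along the wall.* We claim that
$$|\mathcal BW'_{(j)}|_{k_j}\lesssim\tau^{5/4}r\mathfrak d.\tag{9.5}$$
Apply $Z_y^j$ to the equation for $\mathcal BW'$. Its right side is covered by (9.4). The commutator consists of
$$a_{(l)}(W'_u)_{(j-l)},\qquad(\mu,\mu v_3)_{(l)}(W'_{t,z})_{(j-l)}\quad(l\ge1),\qquad(\mu VW'_y)_{(j)}.$$
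For odd $l$, use (9.4). For even $l\ge2$, (9.1) and (9.2) bound the first two terms by $\tau^{1/2}\cdot\tau^{3/4}r\mathfrak d$ and $\tau r\cdot\tau^{1/4}\mathfrak d$.

In the third term at least one derivative falls on $V$. Either that jet is asymmetric and is $O(\tau^{3/2}\mathfrak d)$, or it is $O(\tau^{5/4})$ and another factor is $O(r\mathfrak d)$.

*Step 3: The jet $V_{(j+1)}$.* With various even functions $f$, the equation $F_0=0$ reads
$$V_y=-\frac H{a\mu}+f(q)\,W'_{t,z}+f(q)\,VW'_y+\frac{X_y\,DV}a.$$
We estimate the $j$th jet of each term in $H^{k_j}$.

- The first is $O(\tau^{1/4}\mathfrak d)$ by (9.4), because $H/\mu=-\ell$ is bounded in $H^{m-1}$.
- In the second, the terms in which $f$ is differentiated are $O(\tau^{1/4}\mathfrak d)$, by (9.2), (9.4) and $\tau r\lesssim1$.
- The third is $O(\tau^{5/4}r\mathfrak d)$, as in Step 2.
- In the fourth, both $X_y$ and $DV$ vanish on $\Gamma$, so each carries at most $j-1$ normal derivatives. The asymmetric factor is $O(\tau^{1/2}\mathfrak d+\tau^{5/4}r\mathfrak d)$.

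Hence
$$V_{(j+1)}=\tau^{1/4}f(q)\,Z_{t,z}W'_{(j)}+E,\qquad|E|_{k_j}\lesssim\tau^{3/2}\mathfrak d.$$
With (9.2), this gives the first bound in (9.3).

On $\Gamma$ we have $\mathcal B=\tau^{-1/2}aZ_u-(\mu/\tau)(Z_t+v_3Z_z)$, whose coefficients are $O(\tau^{-1/2}\beta)$. So $\mathcal BE$, and the term in which $\mathcal B$ falls on $f$, are $O(\tau\beta\mathfrak d)$ in $H^{k_{j+1}}$. Next, (9.5), (9.2) and $Za=O(\tau^{1/2})$ give
$$|\mathcal BZ_{t,z}W'_{(j)}|_{k_{j+1}}\lesssim\tau^{5/4}r\mathfrak d.$$
Since $\tau^{3/2}r\le\tau\beta$, the bound for $\mathcal BV_{(j+1)}$ follows.

*Step 4: The jet $(X_y)_{(j+1)}$.* Apply $Z_y^{j+1}$ to $\varsigma X_y=-\rho\mathcal BV$. The principal term was bounded in Step 3. Suppose $l\ge1$ derivatives fall on a coefficient of $V_u$, $V_t$ or $V_z$. Then $l\le j$, since $V_{(0)}=0$.

For even $l$, induction gives the bound $\tau^{-1/2}\beta\cdot\tau^{3/2}\mathfrak d$. For odd $l$, (9.4) and (9.1) give $\tau^{5/4}r\mathfrak d\cdot\tau^{1/4}$. Finally, $(\rho\mu VV_y)_{(j+1)}=O(\tau^{3/2}\mathfrak d)$, by (9.1), (9.4) and Step 3. All of these are $O(\tau\beta\mathfrak d)$. ∎

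### 9.2. The boundary term

Let $\mathfrak a$ be the sum of the $L^2$ norms, on the rescaled cell, of the following normalized quantities: those defining $A_\gamma$ for $|\gamma|=m-1,m$, and those of Proposition 8.1(2) divided by their sizes. Summing over the wall cells of a column, we have $\sum\omega\mathfrak a^2\lesssim A^2$.

**Lemma 9.2.** *Let $|\alpha|=m$, and let $\phi$ be bounded in $C^2$ and supported in a fixed compact part of the interior of $\Gamma$. Then*
$$\Big|\int_\Gamma\phi\,Z^\alpha Y\,Z^\alpha V\Big|\lesssim\tau^{15/4}\,\frac\beta g\,\mathfrak d\,\mathfrak a.$$

*Proof.* If $\alpha_y=0$, then $Z^\alpha V=0$ on $\Gamma$. Otherwise set $\gamma=\alpha-e_y$ and $(\dot X,\dot W)=Z^\gamma(Y,w)$. The trace theorem gives
$$|\dot X|_{1/2}\lesssim\tau^{9/4}r^{1/2}\mathfrak a,\qquad|\dot W|_{1/2}\lesssim\tau^{3/2}\mathfrak a/g.$$
The same bounds hold for every derivative of order $m-1$.

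*Odd $\alpha_y$.* Lemma 9.1 gives $|Z^\alpha Y|_{1/2}\lesssim\tau^{9/4}\beta\mathfrak d$. It suffices to show that $|Z^\alpha V|_{-1/2}\lesssim\tau^{3/2}\mathfrak a/g$. This is clear if $\alpha$ contains a tangential derivative.

Suppose $\alpha_y=m$. On $\Gamma$, the coefficients of $\dot X_y$ and $\dot W'_y$ in $\dot F_0$ vanish. So, with Lipschitz coefficients,
$$a\mu\dot V_y=S_0^\gamma+O(1)(\dot X_t,\dot X_z,\dot X_u,\dot W)+O(\mu)(\dot W_t,\dot W_z).$$
By Proposition 8.1(2), the right side is $O(\tau^{5/4}r\mathfrak a/g)$ in $H^{-1/2}$, as required.

*Even $\alpha_y\ge2$.* Commuting $\mathcal B$ with the tangential derivatives in $Z^\alpha$, Lemma 9.1 gives
$$|Z^\alpha V|_{-1/2}\lesssim\tau^{3/2}\mathfrak d,\qquad|\mathcal BZ^\alpha V|_{-1/2}\lesssim\tau\beta\mathfrak d.$$
On $\Gamma$, the $V$ component of $\dot F_1$ is $\mathcal B\dot V-\mu V_y\dot V+\varsigma\dot X_y/\rho$. By Proposition 8.1(2),
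$$Z^\alpha Y=\tau^{5/4}\big(-\rho\,\mathcal B\dot V/\varsigma+E\big),\qquad|E|_{1/2}\lesssim\tau\beta\mathfrak a/g.$$
Integrate $\mathcal B$ by parts on $\Gamma$. Every resulting term is an $H^{1/2}$–$H^{-1/2}$ pairing with the stated bound. ∎

**Lemma 9.3.** *Summing over the wall cells of a column, $\sum\omega\,(\beta/g)^2\mathfrak d^2\lesssim(\varepsilon+\delta A)^2$.*

*Proof.* By Section 7 and (6.1), $\|w_y\|_{H^{m-1}}\lesssim\varepsilon+\delta A$ on every cell. Also $\beta/g\lesssim r^{1/2}$. Since $r\gtrsim1+(u-u_*)^2/\tau$ and $\omega\lesssim r^{1/24}$, we have $\sum\omega/r\lesssim1$. This handles the first term of $\mathfrak d$.

For the second term, let $f=Z^\gamma w_y$ with $\gamma_t+\gamma_z\ge1$ and $|\gamma|\le m-1$. If $|\gamma|\ge m_0$, then $f$ has size $\tau^{1/4}/g$, and $\tau^{1/4}\beta/g^2\lesssim\tau^{1/12}$.

If $|\gamma|=m_0$, summing the Sobolev inequality over the cells along a $u$-line gives, at each $(t,y,z)$,
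$$\int|f|^2du\lesssim A^2\tau^{19/24},\qquad\int\mu|f|^2du\lesssim A^2\tau^{35/24}.$$
Since $[\gamma]\ge1$, these bounds descend to $|\gamma|<m_0$ by (7.8) and Minkowski's inequality. Finally, $(\beta/g)^2\lesssim\tau^{-1/6}+\tau^{-1/2}\mu$. So the contribution of such an $f$ is at most
$$A^2\tau^{-1/24}\tau^{-1/2}\big(\tau^{-1/6}\tau^{19/24}+\tau^{-1/2}\tau^{35/24}\big)\lesssim A^2\tau^{1/12}.\qquad∎$$

## 10. The energy estimates

**Proposition 10.1.** *If $m$ is large in terms of $C_\diamond$, then $A_\alpha^2\lesssim AR_\alpha$ for all $|\alpha|=m$.*

*Proof.* Fix a column, with center $(\psi(y_0,z_0)-h,\,y_0,z_0)$. Put $\tau'=\psi(y_0,z_0)-t$. Let $\pi_\alpha(\tau')$ be the prefactor of $Z^\alpha$, computed with $\tau'$ and $d(y_0)$. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,K]$ and to $0$ on $[2K,\infty)$.

We apply (5.3) to $(\dot X,\dot W)=\partial^\alpha(Y,w)$ with
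$$\varphi=\frac{\pi_\alpha(\tau')^2\,(\tau')^{-25/4}}{h/\tau'+\tau'/h}\;\chi\Big(\frac{|(y,z)-(y_0,z_0)|}{\tau'}\Big)\,\omega,$$
and integrate over $t_0<t<\psi(y_0,z_0)$. On the support of $\varphi$ we have $\tau\approx\tau'$ and $\tau+d\approx\tau'+d(y_0)$.

The derivatives of $\chi$ have a favorable sign, because $|ev+p^\circ v^\circ|\le Ke$. The derivative of $\pi_\alpha^2$ contributes at most $-m\varphi\mu e/\tau'$. By (7.1), the remaining terms on the first line of (5.3) are at most $C_\diamond\varphi\mu e/\tau'$. They are absorbed when $m$ is large. There is no contribution from $\tau'=0$. The contributions from $t=t_0$ and $u=\pm u_0$ are $O(\varepsilon^2)$ by (6.1).

We therefore control
$$\iint\varphi\Big(\frac{\mu e}\tau+\frac{|W^\flat|^2}{\mu^{1/2}}\Big)\approx\iint\varphi\Big(\frac{\dot X^2}{\tau^2r}+\frac{g^2|W^\flat|^2}{\tau^{1/2}}\Big).$$
By the last inequality in (7.2), we may replace $W^\flat$ by $\dot W$ here. This integral thus dominates the contribution of our column to $A_\alpha^2$.

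It remains to bound the second line of (5.3). Each dyadic range of $\tau'$ meets boundedly many columns, and $(h/\tau'+\tau'/h)^{-1}$ is summable over these ranges. By Cauchy–Schwarz and Proposition 8.1(1), the terms with $\dot F$ are $O(AR_\alpha)$.

For the wall term, take a partition of unity subordinate to wall cells. Cells touching $t=t_0$ or $u=\pm u_0$ are covered by (6.1). By (7.6), $\tau^{-1/2}u_*$ and $\tau^{-1}\mu_*$ have bounded rescaled derivatives of orders one and two. Hence $\omega$, divided by its value at the center, is bounded in $C^2$ on each cell. The face of a cell has area about $\tau^{5/2}$, and $-\frac{25}4+\frac52+\frac{15}4=0$. Lemmas 9.2 and 9.3 now bound the contribution of each column by
$$\sum\omega\,\frac\beta g\,\mathfrak d\,\mathfrak a\lesssim A(\varepsilon+\delta A).\qquad∎$$

## 11. Putting everything together

### 11.1. Proof of Theorem 6.2

Apply Proposition 10.1 inductively along the ordering $\prec$. This gives $A_\alpha\lesssim A(\varepsilon/A+\delta)^\theta$ for all $\alpha$, with some $\theta=\theta(m)>0$. Hence
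$$1\lesssim(\varepsilon/A+\delta)^\theta.$$
The implicit constant does not depend on $\tau_0$. Choosing $\tau_0$ small, we obtain $A\lesssim\varepsilon$. The pointwise bounds then follow from (7.4). ∎

### 11.2. Proof of Theorem 4.1

*Step 1: The highest roof.* Let $\psi$ be regular. The quantities in (6.2) vary continuously along the roofs $t_1+\theta(\psi-t_1)$, $0\le\theta\le1$. They are $O(\varepsilon)$ at $\theta=0$ by (6.1). By Theorem 6.2 they are $O(\varepsilon)$ for $\psi$ itself. In particular, all speeds are less than $K$, so by (L2) the maximum of two regular roofs is regular.

Let $T$ be the supremum of all regular roofs. It is a roof, and a uniform increasing limit of regular ones. The estimates of Section 7 therefore hold on $\mathcal M_T$, with $A\lesssim\varepsilon$.

By (7.4), the functions listed in part 1 of the theorem have time derivatives $O(\tau^{-7/8})$. So they extend continuously to $t=T$. Since $\mu\ge0$, (2.1) gives $T\le\bar T+C\varepsilon$. Wherever $\mu$ vanishes, we also have $|T-\bar T|+|u|\lesssim\varepsilon$.

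*Step 2: The solution extends past each point of the roof where $\mu>0$.* Near such a point, (7.4) shows that Cartesian derivatives of $U$ of order $j\ge1$ are $O(\tau^{-5(j-1)/4})$. Take the ball of radius $4Kh$ at time $h$ below the point, and rescale space and time by $h$. The rescaled derivatives of orders $1\le j\le4$ are $O(h^{(5-j)/4})$.

Cut off to a constant state outside the ball of radius $3K$, and apply (L3). We obtain compatible data in a channel of fixed size. They are unchanged on the ball of radius $2K$, and tend to a constant in $H^4$ as $h\to0$. For small $h$, (L1) gives a solution for rescaled time $2$. By (L2), it extends $U$ to a neighborhood of the point.

*Step 3: $\mu_*$ vanishes on the whole roof.* Let $\mathcal Z\subset\Pi$ be the closed set where it vanishes. For $n\in\Pi$, define
$$\psi^\sharp(n)=\min\Big(\bar T+\tau_0,\ \min_{n'\in\mathcal Z}\Big[T(n')+\frac{|n-n'|}{8K}\Big]\Big).$$
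Then $\psi^\sharp\ge T$, with equality on $\mathcal Z$.

Given a small $h>0$, Step 2 and compactness show that $\min(\psi^\sharp-h,\,T+h')$ is regular for some $h'>0$. It is therefore at most $T$, which forces $\psi^\sharp-h\le T$. Hence $T=\psi^\sharp$. In particular, $\mathcal Z$ is nonempty.

Suppose $n\notin\mathcal Z$. Then $T(n)=T(n')+h/(8K)$ for some $n'\in\mathcal Z$, where $0<h=|n-n'|\lesssim\varepsilon$. Fix $u$ at the zero of $\mu$ above $n'$. Travel down from that zero by time $h$, across to $n$, and up to the roof.

On the horizontal leg $\mu\approx\tau\approx h$, so (7.4) gives $|\partial Y_u|\lesssim\varepsilon$. On the vertical legs $|Y_{ut}|\lesssim\varepsilon$. Thus $Y_u$ changes by $O(\varepsilon h)$, while $\bar\mu$ decreases by at least $h/(16K)$. This makes $\mu$ negative, a contradiction. So $\mathcal Z=\Pi$, and parts 1 and 2 follow.

*Step 4: Regularity of $T$.* We now have $\mu_*\approx\tau$. At $u=u_*$, (7.4) gives
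$$|\partial_tu_*|\lesssim1,\qquad|\partial u_*|\lesssim\tau^{-1/8},\qquad|\partial_t\partial\mu_*|\lesssim\tau^{-5/8},\qquad|\partial_{y,z}\mu_*|\lesssim\varepsilon.\tag{11.1}$$
So $\partial\mu_*$ extends continuously to the roof. The level sets $\{\mu_*=h\}$ are graphs that converge in $C^1$ as $h\to0$. Hence $\|T-\bar T\|_{C^1}\lesssim\varepsilon$, and
$$\partial_yT=-\mu_y/\mu_t\quad\text{at the crease}.\tag{11.2}$$
Here $\mu_y$ may be computed as the limit along the vertical line through the crease point.

*Step 5: Cartesian bounds.* We have $\partial_xp=\varsigma/\mu$ and $|\nabla U|\lesssim1/\mu$. Also $\mu\approx\tau+(u-u_*)^2$ and $|x-x_*|\approx\mu|u-u_*|$. This proves part 3.

Next, $|X(u)-X(u')|\gtrsim|u-u'|^3$, and $X$ and $W$ are Lipschitz. This gives the $C^{1/3}$ bound. Finally, (2.2) and $F_1=0$ yield
$$\nabla v=\frac{\varsigma\,\nu\otimes\nu}{\rho a\mu}+O(|\partial w|),\qquad\nabla s=O(|\partial w|).$$
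The singular term is symmetric, so part 4 follows. ∎

## 12. The boundary layer (Proof of Theorem 4.2)

It suffices to consider an arbitrary sequence of solutions, of sizes $\varepsilon\le\varepsilon_0$, and of points $(y_n,z_n)$ with $y_n\to0$. We must show that $(\partial_yT-\mathcal C\kappa y_n^{2/5})/(\varepsilon y_n^{2/5})\to0$ along a subsequence. We may assume that $\kappa/\varepsilon\to\hat\kappa$, and that all other coefficients at the crease point $\mathfrak p$ above $(0,z_n)$ converge.

### 12.1. The limit system

Put $h=y_n^{4/5}$. Center the coordinates at $\mathfrak p$, and rescale $(t,u,y,z)$ by $(h,h^{1/2},h^{5/4},h)$. We keep the same letters for the rescaled variables and work in the region $|z|<-t$, $y\ge0$.

On compact subsets of this region, and on the vertical lines below them, $r\approx1$ and $\omega\approx1$. Integrating (7.3) in time gives, in the original variables and for $|\gamma|\le m-3$,
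$$|\partial^\gamma Y|\lesssim\varepsilon\tau^{9/4-\langle\gamma\rangle}\ \text{ if }\langle\gamma\rangle>\tfrac94,\qquad|\partial^\gamma w|\lesssim\varepsilon\tau^{3/2-\langle\gamma\rangle}\ \text{ if }\langle\gamma\rangle>\tfrac32.\tag{12.1}$$
Recall that $X_y=0$ on the wall. So along a subsequence, with $\rho c^2$ evaluated at $\mathfrak p$,
$$\frac{X_y}{\varepsilon h}\to P,\qquad\frac{\rho c^2}{2\varsigma}\,\frac{hV_{yy}}\varepsilon\to Q\qquad\text{in }C^{m-6}_{\rm loc}.$$
By (7.6), and since $\mu=\mu_u=0$ at $\mathfrak p$ and $\mu_y=0$ on the wall,
$$\mu/h\to\hat\mu=\mu_1\sigma+\mu_2u^2,\qquad\mu_1=-L\mu,\quad\mu_2=\tfrac12\mu_{uu},\quad\sigma=(\mu_t\,t+\mu_z\,z)/\mu_1.$$
These coefficients are the limiting values at $\mathfrak p$. Note that $L\sigma=-1$.

Differentiate $F_0=0$ once in $y$. On compact sets, $V=O(\varepsilon h^{5/4})$, $X_y=O(\varepsilon h)$ and $\mu_y=O(\varepsilon h^{1/2})$. With (12.1), we find
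$$H_{X_t}X_{ty}+H_{X_z}X_{zy}+H_{W'}\cdot W'_y+a\mu V_{yy}=O(\varepsilon h^{1/4}).$$
By (7.5), $q$ and $W_y/\varepsilon$ differ from their values at $\mathfrak p$ by $O(h^{1/8})$. At $\mathfrak p$ we have $H=0$ and $H_{X_t}=-2\varsigma a/(\rho c^2)$. Moreover, the zero set of $H$ is
$$X_t=v_1-VX_y-v_3X_z+c|\nu|.$$
So, with coefficients frozen at $\mathfrak p$, the first three terms equal $H_{X_t}(LX_y-\kappa)$.

Next, differentiate $\rho\mathcal BV+\varsigma X_y=0$ twice in $y$. This gives
$$\rho aV_{uyy}+\varsigma X_{yyy}=O(\varepsilon h^{-5/4}),$$
where the terms on the left scale like $\varepsilon h^{-3/2}$.

Let $c_0=c/(2|\nu|)$, and let $\partial_\sigma=-L$. In the limit,
$$-P_\sigma=\hat\kappa+\hat\mu Q,\qquad Q_u=-c_0P_{yy},\qquad P|_{y=0}=0.\tag{12.2}$$
The integral curves of $L$ in the $(t,z)$ plane enter only as a parameter.

### 12.2. An explicit solution

Let $\tilde P(\eta)=\frac2\pi\int_0^\infty P\sin(\eta y)\,dy$ for $\eta>0$, in the sense of distributions. Then (12.2) becomes
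$$-\tilde P_\sigma=\frac{2\hat\kappa}{\pi\eta}+\hat\mu\tilde Q,\qquad\tilde Q_u=c_0\eta^2\tilde P.\tag{12.3}$$
Put $k=\mu_1/(c_0\eta^2)$ and
$$f=\int_0^\infty e^{-\mu_1\sigma\theta-\Theta}\,d\theta,\qquad\Theta=\mu_2\Big(u^2\theta+\frac23ku\theta^3+\frac2{15}k^2\theta^5\Big).$$
Since $\frac19<\frac2{15}$, we have $\Theta\approx u^2\theta+k^2\theta^5$. A direct computation gives $\Theta_\theta=k\theta\Theta_u+\mu_2u^2$. Integrating by parts in $\theta$, we obtain
$$\hat\mu f+\frac{f_{u\sigma}}{c_0\eta^2}=1.\tag{12.4}$$
Hence (12.3) is solved by
$$\tilde Q_*=-\frac{2\hat\kappa}{\pi\eta}f,\qquad\tilde P_*=-\frac{2\hat\kappa}{\pi c_0\eta^3}f_u.$$

**Lemma 12.1 (Liouville theorem).** *For $\eta>0$, we have $\tilde P=\tilde P_*$.*

*Proof.* Restrict $\eta$ to a compact interval in $(0,\infty)$, and restrict the parameter to a small interval. Integration over both is understood below. In the limit, $\omega$ is given by its original formula with $\zeta=u/\sqrt{\mu_1\sigma}$. For $R\ge1$, define the *shell norm* of a pair $(f_1,f_2)$ as the square root of
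$$\int_{\sigma\approx R}\int\omega\Big(\frac{|f_1|^2}{1+\zeta^2}+\frac{|f_2|^2}{\sqrt{1+\zeta^2}}\Big)\,du\,d\sigma.$$

Let $J=(m-3)/2$. The bounds $A_\gamma\lesssim\varepsilon$ pass to the limit, and the rescaled columns exhaust all $u$ and all $y>0$. So the $L^2_y$ norms of $\partial_y^{2J}(P,Q)$ have shell norm $O(R^{C_\diamond-5J/2})$. Integrating by parts in $y$ and using Plancherel's theorem,
$$(\tilde P,\tilde Q)=\frac2\pi\sum_{i<J}\frac{(-1)^i}{\eta^{2i+1}}\,\partial_y^{2i}(P,Q)\big|_{y=0}$$
up to an error with that shell norm. The wall jets are determined by (12.2):
$$P=0,\qquad Q=-\frac{\hat\kappa}{\hat\mu},\qquad\partial_y^{2i+2}P=-\frac{\partial_u\partial_y^{2i}Q}{c_0},\qquad\partial_y^{2i+2}Q=\frac{\partial_\sigma\partial_u\partial_y^{2i}Q}{c_0\hat\mu}.$$

On the other hand, $f$ is smooth in $k\ge0$. Each $k$-derivative costs a factor $\theta^{5/2}$ under the integral, so
$$|\partial_k^Jf|+\hat\mu^{1/2}|\partial_k^Jf_u|\lesssim\hat\mu^{-1-5J/2}.$$
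By (12.4), the Taylor coefficients of $f$ at $k=0$ obey the same recursion as the wall jets. Thus $(\tilde P_*,\tilde Q_*)$ has the same expansion, with the same error bound.

The difference $(f_1,f_2)=(\tilde P-\tilde P_*,\tilde Q-\tilde Q_*)$ therefore solves (12.3) without the source, and has shell norm $O(R^{C_\diamond-5J/2})$. The energy $\mathcal E(\sigma)=\int c_0\eta^2\,\omega f_1^2/\hat\mu\,du$ satisfies
$$-\mathcal E'\le-\int\omega_uf_2^2\,du+\frac{C_\diamond}\sigma\mathcal E.$$
The integration by parts is justified by cutting off at large $|u|$, since the shell norms are finite. Averaging over a shell gives $\mathcal E(\sigma)\lesssim_\sigma R^{C_\diamond-5J}$. As $m$ is large, letting $R\to\infty$ shows that $\mathcal E=0$. ∎

### 12.3. Evaluation at the crease

Apply Taylor's formula on the vertical line through the crease point above $(y_n,z_n)$. In the original variables,
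$$\mu_y|_{\rm crease}=O(\varepsilon y_n)+\int_0^{T-t_0}\frac{\tau^{m_0-1}}{(m_0-1)!}\,\partial_t^{m_0}\mu_y\,d\tau.$$
The first term collects the contributions from $t_0$. It is $O(\varepsilon y_n)$ because $\mu_y$ vanishes on the wall. For the same reason, (12.1) gives
$$|\tau^{m_0}\partial_t^{m_0}\mu_y|\lesssim\varepsilon\min\big(\tau^{1/2},\,y_n\tau^{-3/4}\big).$$
By (11.1), the rescaled crease point tends to $(t,u,y,z)=(0,0,1,0)$. Dominated convergence yields
$$\frac{\mu_y|_{\rm crease}}{\varepsilon y_n^{2/5}}\to\int_0^\infty\frac{\sigma^{m_0-1}}{(m_0-1)!}\,(-\partial_\sigma)^{m_0}P_u(\sigma,0,1)\,d\sigma.$$

Here we used that the time derivative of order $m_0$ of $P_u$ is square integrable in $y$, by Lemma 7.1. It is therefore the inverse sine transform of the corresponding derivative of $\tilde P_*$, and depends on $(t,z)$ only through $\sigma$.

At $u=0$ this transform is $O\big(\eta^{-3}(\sigma+\eta^{-4/5})^{-m_0-2}\big)$. So Fubini's theorem applies, and the limit equals
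$$-\frac{2\hat\kappa}{\pi c_0}\int_0^\infty f_{uu}|_{\sigma=u=0}\,\frac{\sin\eta}{\eta^3}\,d\eta.$$
We compute
$$f_{uu}|_{\sigma=u=0}=\int_0^\infty\Big(\frac49\mu_2^2k^2\theta^6-2\mu_2\theta\Big)e^{-\frac2{15}\mu_2k^2\theta^5}d\theta=-\Gamma\Big(\frac25\Big)\Big(\frac{2\mu_2}{15}\Big)^{3/5}k^{-4/5},$$
and
$$\int_0^\infty\eta^{-7/5}\sin\eta\,d\eta=\frac\pi{2\,\Gamma(7/5)\cos(\pi/5)}.$$
The limit is therefore
$$\frac{5\hat\kappa}{2\cos(\pi/5)}\Big(\frac{2\mu_2}{15}\Big)^{3/5}c_0^{-1/5}\mu_1^{-4/5}.$$
With (11.2) and (4.2), this proves Theorem 4.2. ∎

## 13. The first singularity (Proof of Corollary 4.3)

*Step 1: Parts 1 and 2.* Theorem 4.2 gives part 2 and the statement about $T$ in part 1. On the wall, $\partial_yF_0=0$ gives $\mu V_{yy}\to-2\varsigma\kappa/(\rho c^2)$ along the vertical line through the crease point, as in Section 12.1. So $V_{yy}$ is unbounded when $\kappa\ne0$. The graph of $U$ is a Lipschitz graph over $(t,p,y,z)$. Its curvature is therefore unbounded.

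*Step 2: Linear response.* Consider data $\bar U(0)+\varepsilon\dot U+O(\varepsilon^2)$ in $H^N$. By (2.1) and the bound $|Y_{ut}|+|Y_{uu}|\lesssim\varepsilon$, for each small fixed $h>0$,
$$T-\bar T=Y_u(\bar T-h,0,y,z)+O(\varepsilon h+\varepsilon^2).$$
At time $\bar T-h$, (L1) shows that $Y/\varepsilon$ converges to the linearized solution $\dot Y$. Hence, uniformly on $\Pi$,
$$\frac{T-\bar T}\varepsilon\to\mathcal T[\dot U]:=\lim_{h\to0}\dot Y_u(\bar T-h,0,\cdot,\cdot).$$
The limit is continuous, and it is linear in $\dot U$. By (7.5), $w_y$ changes by $O(\varepsilon h^{1/8})$ after time $\bar T-h$. So in the same way, $\kappa/\varepsilon$ converges uniformly to a limit that depends only on $\dot U$.

*Step 3: A perturbation with $\mathcal T=-\cos\pi y$.* Linearize (5.1) at the background. Take $\dot v_3=\dot s=0$ and
$$(\dot Y,\dot v_1,\dot V)=(f_1\cos\pi y,\ f_2\cos\pi y,\ f_3\sin\pi y),$$
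with $f_i=f_i(t,u)$. The equations become
$$\partial_tf_1=f_2+\frac{\rho c\bar\mu}{2\varsigma}(\pi cf_3+\partial_tf_2),\qquad(2c\partial_u-\bar\mu\partial_t)f_2=-\pi c\bar\mu f_3,\qquad(c\partial_u-\bar\mu\partial_t)f_3=\frac{\pi\varsigma}\rho f_1.$$
In the unknowns $f_1-\rho c\bar\mu f_2/(2\varsigma)$, $f_2$ and $f_3$, this is a diagonal system with smooth coefficients near $(\bar T,0)$. The line $u=t-\bar T$ is noncharacteristic there. Solve locally by characteristics, with $(f_1,f_2,f_3)=(-u,0,0)$ on this line. At $(\bar T,0)$ the first equation gives $\partial_tf_1=0$, so $\partial_uf_1=-1$.

At a time slightly before $\bar T$, convert this solution to Cartesian variables and cut it off in $x$. Then solve the linearized Euler equations back to $t=0$. By finite speed of propagation, the resulting compactly supported data $\dot U_1$ satisfy $\mathcal T[\dot U_1]=-\cos\pi y$. They are compatible by reflection symmetry.

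*Step 4: Adding shear.* Let $\phi(x)$ be a cutoff equal to $1$ near the initial position of the background particle that reaches the singularity. Fix $M\ge0$. Add $\varepsilon M\dot U_1$ to the background data, add $\varepsilon\phi(x)y(1-y)$ to $v_1$, and restore compatibility by (L3). The data have the form
$$\bar U(0)+\varepsilon(M\dot U_1+\dot U_2)+O(\varepsilon^2),$$
with $\dot U_2$ independent of $M$.

These flows are two-dimensional and isentropic, so the vorticity divided by the density is transported. On the walls, the vorticity is $-\partial_yv_1$. Hence $\kappa/\varepsilon$ tends to a positive constant on both walls.

Take first $M=0$. By Theorem 4.2, $T$ is increasing on an interval $[0,y_0]$ independent of $\varepsilon$. So $\mathcal T[\dot U_2]$ is nondecreasing there. It follows that for large $M$, the function $-M\cos\pi y+\mathcal T[\dot U_2]$ attains its minimum only at $y=0$. Fix such an $M$.

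Now consider all data within $H^N$ distance $\varepsilon^2$ of these. By Step 2, they have $\kappa\gtrsim\varepsilon$ on the walls when $\varepsilon$ is small. Theorem 4.2 gives $\partial_yT>0$ for $0<y\le y_M$, with $y_M$ independent of $\varepsilon$. Step 2 also shows that, for small $\varepsilon$, every minimum point of $T$ has $y<y_M$. So every minimum point has $y=0$. This is the first open set in part 3.

Reversing the sign of the shear gives $\kappa<0$ on both walls. Part 2 then provides the second open set. ∎
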